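\documentclass[10pt, a4paper]{amsart}
\usepackage{amssymb, amsmath, amsfonts, mathrsfs, amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,includeheadfoot,margin=2.54cm]{geometry}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ac}{\mathrm{ac}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}[thm]{Example}

\begin{document}

\title{Delta-invariants and Kawamata--Viehweg vanishing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove a version of the Kawamata--Viehweg vanishing theorem which allows a negative part, of size controlled by the $\delta$-invariant. Let $(X,\Delta)$ be a projective klt pair of dimension $n$ with an action of a connected or finite group $G$, let $M$ be ample with $\delta_G(X,\Delta;M)\geqslant 1$, and let $P$ be nef with $G$-invariant class. If $D-(K_X+\Delta)-M+P$ is nef, then $H^j(X,\OO_X(D))=0$ for $j>n\,P\cdot M^{n-1}/M^n$. Both numerical bounds are optimal. The proof constructs a singular subsolution of the $J$-equation whose multiplicity along every divisorial valuation is at most the expected vanishing order. We give applications to cohomology and nef cones of $K$-semistable Fano varieties.
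\end{abstract}

\maketitle

\section{Introduction}

The $\delta$-invariant of Fujita--Odaka \cite{FO18} and Blum--Jonsson \cite{BlJ20} was introduced in order to detect $K$-stability. Golota \cite{Gol20} defined its analogue $\delta_G$ for a variety with an action of a connected group $G$, using only $G$-invariant valuations, and proved the following.

\begin{thm}[\cite{Gol20}] \label{thm:Golota} A $\QQ$-Fano variety $X$ is $G$-equivariantly $K$-semistable if and only if $\delta_G(X,-K_X)\geqslant 1$.
\end{thm}

Disconnected groups were treated in \cite{Zhu21, LZ22}, and Zhuang \cite{Zh21} showed that equivariant $K$-semistability is the same as $K$-semistability. So the condition $\delta_G\geqslant 1$ is well understood for the anticanonical polarization. Less is known about what $\delta_G$ says for other polarizations, or when a large group makes it much greater than one. In this paper we show that it controls the cohomology of divisors which are not positive. Our model is the following classical result.

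\begin{thm}[\cite{Kaw82, Vie82}] \label{thm:KV} Let $X$ be a smooth projective variety of dimension $n$, and let $N$ be a nef divisor of numerical dimension $\nu$. Then $H^j(X,K_X+N)=0$ for $j>n-\nu$.
\end{thm}

Every divisor is a difference $M-P$ of an ample and a nef one. We measure the size of $P$ by its {\em slope} $$\mu_M(P)=n\,\frac{P\cdot M^{n-1}}{M^n}.$$ By Siu's criterion $M-P$ is big if $\mu_M(P)<1$, and the algebraic Morse inequalities bound the cohomology of large multiples of $M-P$ (see \cite{Dem12}). These statements are asymptotic, and a bound on the slope alone does not make $H^j(X,K_X+M-P)$ vanish. Our main result says that the missing condition is a bound on the $\delta$-invariant.

\begin{thm}[see Theorem \ref{thm:Main} below] \label{thm:Main1} Let $(X,\Delta)$ be a projective klt pair and let $G\subset\aut(X,\Delta)$ be a connected algebraic subgroup, possibly trivial. Let $M$ be an ample $\QQ$-divisor with $\delta_G(X,\Delta;M)\geqslant 1$ and let $P$ be a nef $\QQ$-divisor. If $D$ is a $\QQ$-Cartier Weil divisor such that $D-(K_X+\Delta)-M+P$ is nef, then $$H^j(X,\OO_X(D))=0\qquad\mbox{for all } j>\mu_M(P).$$
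\end{thm}

The divisor $D-(K_X+\Delta)$ does not have to be pseudoeffective. Theorem \ref{thm:KV} is a limiting case (Remark \ref{rmk:KV}). The range of $j$ cannot be enlarged, and the hypothesis $\delta_G\geqslant 1$ cannot be replaced by $\delta_G\geqslant 1-\varepsilon$ (Examples \ref{exa:Range} and \ref{exa:Sharp}).

Section 2 contains the definitions. In Section 3 we prove the analytic result behind Theorem \ref{thm:Main1}. Given a K\"ahler form $\alpha\in c_1(P)$, the $J$-equation asks for a K\"ahler form $\omega\in c_1(M)$ with $\tr_\omega\alpha=\mu_M(P)$. A solution would give the vanishing by the Bochner--Kodaira method. But solutions exist only under numerical conditions on all subvarieties \cite{Che21}, so singularities must be allowed. We show that they can be kept below the expected vanishing order $S_M$, for all valuations at once.

\begin{thm}[see Theorem \ref{thm:Sub} below] \label{thm:Sub1} Let $Y$ be a smooth projective variety, let $M$ and $P$ be ample $\QQ$-divisors and let $\alpha\in c_1(P)$ be a K\"ahler form. For every $c>\mu_M(P)$ there is a closed positive current $T\in c_1(M)$ with algebraic singularities, which is a K\"ahler form with $\tr_T\alpha\leqslant c$ on a Zariski open set, and which satisfies $$v(T)\leqslant S_M(v)\qquad\mbox{for every divisorial valuation } v.$$
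\end{thm}

Singular solutions of the $J$-equation in the unstable case, and the birational minimal slope, were introduced by Datar, Mete and Song \cite{DMS23}. They were studied further by Fu \cite{Fu26} and Liu \cite{Liu26}, and regularization of singular subsolutions is discussed by Fang and Ma \cite{FM26}. The new point of Theorem \ref{thm:Sub1} is the bound on the singularities. To obtain it we average over a whole family of subsolutions, which plays the role of a Harder--Narasimhan filtration. The individual subsolutions come from Lamari's duality argument \cite{Lam99} combined with Yau's theorem, following an idea of Chiose \cite{Chi16} and Popovici \cite{Pop16}. We regularize them by Demailly's method \cite{Dem92}. Theorem \ref{thm:Sub1} also gives a sharp bound on the base locus in Siu's criterion (Corollary \ref{cor:Siu}).

In Section 4 we prove Theorem \ref{thm:Main1}. Section 5 is devoted to Fano varieties.

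\begin{cor}[see Corollary \ref{cor:Fano} and Proposition \ref{prop:Nef} below] Let $X$ be a $K$-semistable $\QQ$-Fano variety, let $P$ be a nef $\QQ$-divisor and put $\mu=\mu_{-K_X}(P)$.
\begin{enumerate}
\item If $D$ is a $\QQ$-Cartier Weil divisor and $D+P$ is nef, then $H^j(X,\OO_X(D))=0$ for $j>\mu$.
\item If $K_X$ is Cartier, then $-2\mu K_X-P$ is nef.
\end{enumerate}
\end{cor}

These are necessary conditions for $K$-semistability; we do not prove a converse, and we obtain no new examples of $K$-stable varieties. In Section 6 we extend Theorem \ref{thm:Main1} to finite groups.

\section{General definitions}

\subsection{Notation and conventions} All varieties are defined over $\mathbb{C}$, and the varieties $X$ and $Y$ are projective of dimension $n$. The boundary $\Delta$ of a klt pair is an effective $\QQ$-divisor. Nef divisors are assumed to be $\QQ$-Cartier, and we often omit pullbacks to birational models from the notation. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\beta_\psi=\beta+dd^c\psi$. The absolutely continuous part of a positive $(1,1)$-current $T$ is denoted by $T_{\ac}$. A K\"ahler form on a singular variety means a positive rational combination of pullbacks of Fubini--Study forms under projective embeddings.

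\subsection{Valuations and thresholds}

\begin{defi}[\cite{BlJ20, Gol20}] Let $(X,\Delta)$ be a klt pair and let $M$ be a big $\QQ$-divisor. For a prime divisor $E$ over $X$ and $v=\ord_E$ we denote by $A_{X,\Delta}(v)$ the log discrepancy, and we put $$S_M(v)=\frac{1}{\Vol(M)}\int_0^\infty\Vol(M-tE)\,dt.$$ For a connected algebraic subgroup $G\subset\aut(X,\Delta)$ we define $$\delta_G(X,\Delta;M)=\inf_v\frac{A_{X,\Delta}(v)}{S_M(v)},$$ where $v$ runs over the $G$-invariant divisorial valuations. If there are none, then $\delta_G=\infty$.
\end{defi}

We have $\delta_G(X,\Delta;tM)=t^{-1}\delta_G(X,\Delta;M)$ for $t>0$. The trivial group gives the usual $\delta$-invariant, which is positive \cite{BlJ20}.

\subsection{Traces} Let $\alpha$ and $\omega$ be positive definite $(1,1)$-forms on a complex vector space of dimension $n$. We put $\tr_\omega\alpha=n\,\alpha\wedge\omega^{n-1}/\omega^n$. This is a strictly convex decreasing function of $\omega$. Therefore the set $$\CC(\alpha,c)=\{\omega>0\mid \tr_\omega\alpha\leqslant c\}$$ is convex and is stable under adding semipositive forms. Its elements satisfy $\omega\geqslant\alpha/c$, so it is closed. If $0<\alpha_0\leqslant\alpha$ then $\CC(\alpha,c)\subset\CC(\alpha_0,c)$. On $\CC(\alpha,c)$ the volume form $$(c-\tr_\omega\alpha)\,\omega^n=c\,\omega^n-n\,\alpha\wedge\omega^{n-1}$$ is nonnegative and increases with $\omega$. For forms on a manifold all of this is understood pointwise.

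\subsection{Algebraic singularities} Let $Y$ be a smooth projective variety and let $\beta$ be a smooth closed $(1,1)$-form representing a $\QQ$-divisor $M$.

\begin{defi} Let $\mathfrak a\subset\OO_Y$ be a nonzero ideal and let $\gamma\in\QQ_{>0}$. A $\beta$-psh function $\psi$ has {\em algebraic singularities of type $\mathfrak a^\gamma$} if there is a log resolution $p\colon Y'\to Y$ of $\mathfrak a$, with $\mathfrak a\cdot\OO_{Y'}=\OO_{Y'}(-Z)$, such that $$p^*\beta_\psi=\theta+\gamma[Z]$$ for a smooth semipositive form $\theta$. We then put $v(\psi)=v(\beta_\psi)=\gamma\, v(\mathfrak a)$ for a divisorial valuation $v$. If a K\"ahler form $\alpha$ on $Y$ is fixed, we also put $$V(\psi)=\int_{Y'}\theta^n,\qquad W(\psi)=n\int_{Y'}p^*\alpha\wedge\theta^{n-1}.$$
\end{defi}

For $v=\ord_E$, the class $M-v(\psi)E$ on a high enough model is the sum of the nef class $\{\theta\}$ and an effective divisor. Hence \begin{equation}\label{eq:Vol}\Vol(M-tE)\geqslant V(\psi)\qquad\mbox{for } 0\leqslant t\leqslant v(\psi).\end{equation}

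\begin{rmk}\label{rmk:Sum} Rational convex combinations of functions with algebraic singularities have algebraic singularities. If $\psi_1,\ldots,\psi_s$ are of types $\mathfrak a_1^\gamma,\ldots,\mathfrak a_s^\gamma$, then $\psi=\gamma\log\sum_i e^{\psi_i/\gamma}$ is of type $(\sum_i\mathfrak a_i)^\gamma$. At a point where all $\psi_i$ are smooth, $\beta_\psi$ dominates a convex combination of the forms $\beta_{\psi_i}$.
\end{rmk}

\section{Subsolutions with small singularities}

In this section we prove Theorem \ref{thm:Sub1} in the following more general form.

\begin{thm}\label{thm:Sub} Let $Y$ be a smooth projective variety with an action of a connected algebraic group $G$. Let $\beta$ be a smooth semipositive form representing a big $\QQ$-divisor $M$, and let $\alpha$ be a K\"ahler form representing a $\QQ$-divisor $P$. For every $c>\mu_M(P)$ there is a $\beta$-psh function $\psi$ with algebraic singularities of type $\mathfrak b^\gamma$ such that
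\begin{enumerate}
\item $\beta_\psi\in\CC(\alpha,c)$ on a nonempty Zariski open set;
\item $v(\psi)\leqslant S_M(v)$ for every divisorial valuation $v$;
\item the ideal $\mathfrak b$ is $G$-invariant.
\end{enumerate}
\end{thm}

We divide the proof into Propositions \ref{prop:Exist}, \ref{prop:Reg} and \ref{prop:Mass}. In these three propositions $\beta$ is assumed to be K\"ahler.

\subsection{Existence of subsolutions} For $c\geqslant 0$ we define $$F(c)=\sup\left(c\,M'^n-n\,P\cdot M'^{n-1}\right).$$ The supremum is taken over all smooth projective birational models $p\colon Y'\to Y$ and all ample $\QQ$-divisors $M'$ on $Y'$ such that $p^*M-M'$ is numerically equivalent to an effective $\QQ$-divisor. The function $F$ is a supremum of affine functions with slopes in $[0,M^n]$, so it is convex with slopes in the same interval. Taking $M'=tM$ with $t\to0$ or $t=1$ we get \begin{equation}\label{eq:F}F(0)=0,\qquad F(c)\geqslant (c-\mu_M(P))\,M^n.\end{equation} Suppose that $\psi$ has algebraic singularities and $V(\psi)>0$. By Kodaira's lemma the big and nef class $\{\theta\}$ is a limit of classes $M'$ as above. Therefore \begin{equation}\label{eq:FV}F(c)\geqslant c\,V(\psi)-W(\psi)\qquad\mbox{for all } c\geqslant0.\end{equation}

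\begin{prop}\label{prop:Exist} Let $0<m<F(c)$. Then there is a closed positive current $T=\beta_\varphi$ such that $T_{\ac}\in\CC(\alpha,c)$ almost everywhere and $$\int_Y(c-\tr_{T_{\ac}}\alpha)\,T_{\ac}^n\geqslant m.$$
\end{prop}

\begin{proof} Choose $p\colon Y'\to Y$ and $M'$ as above, and a smooth positive volume form $f$ on $Y$, with $$\int_Yf=c\,M'^n-n\,P\cdot M'^{n-1}\geqslant m.$$ For a positive definite form $\omega$ at a point $y\in Y$ put $\Psi(\omega)=\tr_\omega\alpha+f/\omega^n$. This function is strictly convex and decreasing. The set $\CC_y=\{\Psi\leqslant c\}$ is closed, convex and stable under adding semipositive forms. It is enough to find $T$ with $T_{\ac}(y)\in\CC_y$ for almost all $y$.

Let $\Omega$ be a smooth positive definite $(n-1,n-1)$-form. At each point, $\omega\wedge\Omega$ attains its minimum on $\CC_y$ at a unique form $\omega_\Omega$, which depends continuously on $y$ and $\Omega$. We have $\Psi(\omega_\Omega)=c$. The Lagrange multiplier is a continuous positive volume form $\lambda$ such that $\eta\wedge\Omega=-d\Psi_{\omega_\Omega}(\eta)\,\lambda$ for all real $(1,1)$-forms $\eta$. By convexity of $\Psi$, \begin{equation}\label{eq:Lagr}(\omega-\omega_\Omega)\wedge\Omega\geqslant(c-\Psi(\omega))\,\lambda\qquad\mbox{for every }\omega>0.\end{equation} The functional $\Phi(\Omega)=\int_Y\omega_\Omega\wedge\Omega$ is continuous and concave. We claim that \begin{equation}\label{eq:Dual}\int_Y\beta\wedge\Omega\geqslant\Phi(\Omega)\qquad\mbox{if } dd^c\Omega=0.\end{equation}

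Fix $\varepsilon>0$, and choose a smooth positive volume form $\lambda'\geqslant p^*\lambda$ on $Y'$ with $\int\lambda'\leqslant\int\lambda+\varepsilon$. By Yau's theorem \cite{Yau78} there are a K\"ahler form $\omega\in c_1(M')$ and a constant $\kappa>0$ with $\omega^n=\kappa\lambda'$. Integrating over the locus where $p$ is an isomorphism, we get $$\int\Psi(\omega)\,\lambda\leqslant\frac1\kappa\int\Psi(\omega)\,\omega^n=\frac1\kappa\left(n\,P\cdot M'^{n-1}+\int f\right)=\frac{c\,M'^n}{\kappa}=c\int\lambda'.$$ So (\ref{eq:Lagr}) gives $\int\omega\wedge p^*\Omega\geqslant\Phi(\Omega)-c\varepsilon$. The form $p^*\Omega$ is semipositive and $dd^c$-closed, and the class $p^*M-M'$ is effective. Hence $\int\omega\wedge p^*\Omega\leqslant\int\beta\wedge\Omega$, and (\ref{eq:Dual}) follows.

Let $\mathcal A$ be the Fr\'echet space of smooth real $(n-1,n-1)$-forms. By (\ref{eq:Dual}), the open convex subset $\{(\Omega,t)\mid\Omega>0,\ t<\Phi(\Omega)\}$ of $\mathcal A\times\RR$ does not meet the linear subspace $\{(\Omega,\int\beta\wedge\Omega)\mid dd^c\Omega=0\}$. By the Hahn--Banach theorem the subspace lies in a closed hyperplane which misses the convex set. This hyperplane does not contain the line $\{\beta^{n-1}\}\times\RR$, so it is the graph of a current $T$. We have $\langle T,\Omega\rangle\geqslant\Phi(\Omega)$ for all $\Omega>0$; in particular $T$ is positive. The current $T-\beta$ vanishes on the kernel of $dd^c$. This operator has closed image, namely the top degree forms with zero integral. Hence $T=\beta+dd^c\varphi$ for a $\beta$-psh function $\varphi$.

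Finally, let $\Omega_0>0$ have constant coefficients in a chart, and let $\chi\geqslant0$ be a test function there. Taking $\Omega=\chi\Omega_0+\varepsilon\beta^{n-1}$ and letting $\varepsilon\to0$ we obtain the inequality of measures $T\wedge\Omega_0\geqslant\min_{\omega\in\CC_y}\omega\wedge\Omega_0$. The same inequality then holds for $T_{\ac}$ almost everywhere. Using a countable dense set of forms $\Omega_0$ we conclude that $T_{\ac}(y)\in\CC_y$ for almost all $y$.
\end{proof}

\subsection{Regularization} Let $T=\beta_\varphi\geqslant 0$ satisfy $T_{\ac}\in\CC(\alpha,c)$ almost everywhere. Consider a coordinate ball and a form $\alpha_0$ with constant coefficients such that $0<\alpha_0\leqslant\alpha$ near its closure. Let $\rho_\varepsilon$ be the standard radial mollifiers. Since $T\geqslant T_{\ac}$ and $\CC(\alpha_0,c)$ is convex, on this ball we have \begin{equation}\label{eq:Conv}T*\rho_\varepsilon\in\CC(\alpha_0,c)\end{equation} for small $\varepsilon$.

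\begin{prop}\label{prop:Reg} For $T$ as above and every $\eta>0$ there is a function $\psi$ with algebraic singularities such that $\varphi-\psi$ is bounded above and $$(1+\eta)\beta+dd^c\psi\in\CC(\alpha,(1+\eta)c)$$ outside the poles of $\psi$.
\end{prop}

\begin{proof} We check that the approximation by local Bergman kernels from \cite{Dem92} preserves the trace condition. Choose finitely many triples of concentric coordinate balls $B_i''\Subset B_i'\Subset B_i$ such that the $B_i''$ cover $Y$. We take them so small that near $\bar B_i$ we have $\beta=dd^cb_i$ and $\alpha_i\leqslant\alpha\leqslant(1+\eta)\alpha_i$, where $\alpha_i$ has constant coefficients. For $l\in\mathbb{N}$ let $K_i(y)$ be the supremum of $|h(y)|^2$ over all holomorphic functions $h$ on $B_i$ with $\int_{B_i}|h|^2e^{-l(b_i+\varphi)}\leqslant1$. We claim that \begin{equation}\label{eq:Berg}\tfrac1l\,dd^c\log K_i\in\CC(\alpha_i,c)\qquad\mbox{where } K_i>0.\end{equation}

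First replace $b_i+\varphi$ by the smooth weight $w=(b_i+\varphi)*\rho_\varepsilon$, and let $K$ be the corresponding kernel. Fix $y\in B_i$, and let $k$ be the function of norm one with $|k(y)|^2=K(y)$. It is orthogonal to all functions vanishing at $y$. Let $\ell$ be a nonzero affine function with $\ell(y)=0$. Then $\bar\ell k$ is orthogonal to all holomorphic functions, so it is the minimal solution of $\bar\partial u=k\,d\bar\ell$. H\"ormander's estimate gives $$\|\ell k\|^2=\|\bar\ell k\|^2\leqslant\frac1l\int_{B_i}|d\ell|^2_{i\partial\bar\partial w}\,|k|^2e^{-lw}.$$ On the other hand, the value of the Levi form of $\log K$ on a vector $\xi$ at $y$ is $$\sup_{h(y)=0}\frac{|dh(\xi)|^2}{K(y)\,\|h\|^2}\geqslant\frac{|d\ell(\xi)|^2}{\|\ell k\|^2},$$ as we see by taking $h=\ell k$. Hence $|d\ell|^2_{i\partial\bar\partial\log K}\leqslant\|\ell k\|^2$ at $y$. Write $\alpha_i=\frac{i}{2\pi}\sum_sd\ell_s\wedge d\bar\ell_s$ and add these inequalities for $\ell=\ell_1,\ldots,\ell_n$. Since $|k|^2e^{-lw}$ is a probability density, (\ref{eq:Conv}) yields (\ref{eq:Berg}) for $K$. As $\varepsilon\to0$ the kernels $K$ decrease to $K_i$, by Montel's theorem and Fatou's lemma. Their sesquiholomorphic extensions are locally bounded, so the derivatives converge too. This proves (\ref{eq:Berg}).

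Put $u_i=K_ie^{-lb_i}$. We recall three standard facts (see \cite{Dem92, Dem12}), in which $C$ does not depend on $l$.
\begin{itemize}
\item $u_i\geqslant C^{-1}e^{l\varphi}$, by the Ohsawa--Takegoshi theorem.
\item $u_i\leqslant Cu_j$ on $\bar B_i'\cap\bar B_j'$. Indeed, on a small ball of fixed radius around a point $y$ the two weights differ by the real part of a holomorphic function. A cutoff and H\"ormander's estimate, with the extra weight $2n\log|\cdot-y|$, transfer a function from this ball to $B_j$ without changing its value at $y$.
\item The functions of finite norm generate the multiplier ideal $\mathcal J(l\varphi)$ on $B_i$. So on a log resolution of this ideal, $u_i$ is a smooth positive multiple of the squared modulus of a local generator.
\end{itemize}
Choose smooth functions $\tau_i\leqslant 0$, independent of $l$, with $\tau_i=0$ on $B_i''$ and $\tau_i\leqslant-\log C-2$ near $\partial B_i'$. Let $l\psi(y)$ be a regularized maximum of the numbers $\log u_i(y)+\tau_i(y)$ with $y\in B_i'$, chosen to ignore the arguments which are smaller than the maximum by at least $1$. Then $\psi$ has algebraic singularities of type $\mathcal J(l\varphi)^{1/l}$, and $\varphi-\psi$ is bounded above. Outside the poles, $\beta_\psi+(C'/l)\beta$ dominates a convex combination of the forms (\ref{eq:Berg}), with $C'$ independent of $l$. These forms lie in $\CC(\alpha,(1+\eta)c)$, so it remains to take $l\geqslant C'/\eta$.
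\end{proof}

Next we show that the regularization loses almost no mass.

\begin{prop}\label{prop:Mass} Suppose that $F(c)>0$. For every $\varepsilon>0$ there is a $\beta$-psh function $\psi$ with algebraic singularities such that $\beta_\psi\in\CC(\alpha,c+\varepsilon)$ outside the poles and $$(c+\varepsilon)V(\psi)-W(\psi)\geqslant F(c)-\varepsilon.$$
\end{prop}

\begin{proof} Take $T=\beta_\varphi$ from Proposition \ref{prop:Exist}, with $m$ close to $F(c)$, and take $\psi'$ from Proposition \ref{prop:Reg}, with $\eta$ small and rational. Put $\beta'=(1+\eta)\beta$, $c'=(1+\eta)c$ and $T'=\beta'_\varphi\geqslant T$. Let $Y^\circ$ be the complement of the poles of $\psi'$. We will prove that \begin{equation}\label{eq:Mass}\int_{Y^\circ}c'(\beta'_{\psi'})^n-n\,\alpha\wedge(\beta'_{\psi'})^{n-1}\geqslant m.\end{equation} This suffices. Indeed, $\psi=\psi'/(1+\eta)$ then satisfies $\beta_\psi\in\CC(\alpha,(1+\eta)^2c)$ and $(1+\eta)^2c\,V(\psi)-W(\psi)\geqslant(1+\eta)^{1-n}m$.

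Let $\chi$ be a smooth convex function with $\chi(t)=0$ for $t\leqslant-1$ and $\chi(t)=t$ for $t\geqslant1$. For $k>0$ put $$u=\psi'+\chi(\varphi-\psi'+k),\qquad Y_k=\{y\in Y^\circ\mid\varphi-\psi'+k>1\}.$$ Consider a small ball in $Y^\circ$ and a constant form $\alpha_0\leqslant\alpha$ on it. By mollifying a local potential we obtain smooth functions $\varphi_s$ decreasing to $\varphi$ as $s\to0$, with $\beta'_{\varphi_s}=T'*\rho_s$. The functions $u_s=\psi'+\chi(\varphi_s-\psi'+k)$ decrease to $u$, and $$\beta'_{u_s}\geqslant\chi'\cdot (T'*\rho_s)+(1-\chi')\,\beta'_{\psi'}\in\CC(\alpha_0,c').$$ Thus $u$ is $\beta'$-psh, and the forms $c'(\beta'_{u_s})^n-n\,\alpha_0\wedge(\beta'_{u_s})^{n-1}$ are nonnegative. At every point of $Y_k$ we have $\beta'_{u_s}=T'*\rho_s$, and this tends to $T'_{\ac}$ almost everywhere. By the Bedford--Taylor convergence theorem \cite[Chapter III, \S3]{Dem} and Fatou's lemma, $$c'(\beta'_u)^n-n\,\alpha_0\wedge(\beta'_u)^{n-1}\geqslant\mathbf 1_{Y_k}\,(c-\tr_{T_{\ac}}\alpha)\,T_{\ac}^n.$$ On small balls $\alpha_0$ can be taken arbitrarily close to $\alpha$. So the same inequality holds on $Y^\circ$ with $\alpha$ in place of $\alpha_0$.

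The difference $u-\psi'$ is bounded. On a log resolution it extends to a bounded $\theta$-psh function, where $\theta$ is the smooth part of $\beta'_{\psi'}$. Its mixed Monge--Amp\`ere measures put no mass on divisors, and their total masses are cohomological. Hence the integral of $c'(\beta'_u)^n-n\,\alpha\wedge(\beta'_u)^{n-1}$ over $Y^\circ$ equals the left-hand side of (\ref{eq:Mass}). Letting $k\to\infty$ we obtain (\ref{eq:Mass}).
\end{proof}

\subsection{Averaging} We will see that the subsolution with bound $c$ has volume at least about $F'(c)$. By (\ref{eq:F}), the probability measure $F''/M^n$ has mean at most $\mu_M(P)$. We average the subsolutions with respect to a discrete version of this measure.

\begin{proof}[Proof of Theorem \ref{thm:Sub}] {\em Step 1: properties (1) and (2) for $\beta$ K\"ahler.} Choose $h>0$ with $\mu_M(P)+3h<c$, an integer $J$ with $Jh\geqslant\max_Y\tr_\beta\alpha$, and a rational number $0<\varepsilon\leqslant1/J$. For $1\leqslant j\leqslant J$ put $$x_j=\frac{F(jh)-F((j-1)h)}{h\,M^n},\qquad y_j=\max\{0,\ \varepsilon\lceil x_j/\varepsilon\rceil-\varepsilon\}.$$ Put also $y_0=0$ and $y_{J+1}=1$. By convexity of $F$ we have $0\leqslant x_1\leqslant\ldots\leqslant x_J\leqslant1$. The numbers $y_j$ are rational and nondecreasing. For $1\leqslant j\leqslant J$ they satisfy $y_j\geqslant x_j-\varepsilon$, and $y_j<x_j$ unless $y_j=0$.

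Let $j\leqslant J$ and $y_j>0$. Then $F(jh)>0$. For small $\eta\in(0,h)$, Proposition \ref{prop:Mass} gives a function $\psi_j$ with $$\beta_{\psi_j}\in\CC(\alpha,(j+1)h),\qquad (jh+\eta)V(\psi_j)-W(\psi_j)\geqslant F(jh)-\eta.$$ Subtracting the inequality (\ref{eq:FV}) at the point $(j-1)h$, we get $(h+\eta)V(\psi_j)\geqslant h\,x_jM^n-\eta$. So we may assume that $$V(\psi_j)\geqslant y_jM^n.$$ The function $\psi_{J+1}=0$ has the same trace and volume bounds for $j=J+1$. We define $$\psi=\sum_j(y_j-y_{j-1})\,\psi_j,$$ the sum being over the indices with $y_j>0$. By convexity of the trace, summation by parts and (\ref{eq:F}), outside the poles we have \begin{align*}\tr_{\beta_\psi}\alpha&\leqslant\sum_{j=1}^{J+1}(y_j-y_{j-1})(j+1)h=2h+h\sum_{j=1}^J(1-y_j)\\&\leqslant3h+Jh-\frac{F(Jh)}{M^n}\leqslant3h+\mu_M(P)<c.\end{align*} Let $v=\ord_E$. For every $t\geqslant0$, the inequality (\ref{eq:Vol}) gives $$\frac{\Vol(M-tE)}{M^n}\geqslant\max\{y_j\mid v(\psi_j)\geqslant t\}\geqslant\sum_{j\colon v(\psi_j)\geqslant t}(y_j-y_{j-1}),$$ where the maximum of the empty set is $0$. Integrating over $t$ we obtain $S_M(v)\geqslant v(\psi)$.

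{\em Step 2: properties (1) and (2) in general.} There is an effective $\QQ$-divisor $N$ such that $M_\varepsilon=M-\varepsilon N$ is ample for all small rational $\varepsilon>0$. Choose a metric on $N$ whose curvature $\Theta$ makes $\beta-\varepsilon\Theta$ a K\"ahler form. Fix $c_1$ with $\mu_M(P)<c_1<c$. For small $\varepsilon$, Step 1 applies to $\beta-\varepsilon\Theta$ and $c_1$ and gives a function $\psi_0$. The function $\psi_1=\psi_0+\varepsilon\log|s_N|^2$ is $\beta$-psh, and $\beta_{\psi_1}\in\CC(\alpha,c_1)$ outside its poles.

For $v=\ord_E$ we have $\Vol(M-tE)\geqslant M_\varepsilon^n$ if $t\leqslant\varepsilon v(N)$, and $\Vol(M-(\varepsilon v(N)+t)E)\geqslant\Vol(M_\varepsilon-tE)$ if $t\geqslant0$. Therefore $$S_M(v)\geqslant\kappa\,(\varepsilon v(N)+S_{M_\varepsilon}(v))\geqslant\kappa\, v(\psi_1),\qquad\mbox{where }\kappa=M_\varepsilon^n/M^n\leqslant1.$$ So $\psi=\kappa\psi_1$ satisfies (2). Since $\beta_\psi\geqslant\kappa\beta_{\psi_1}$, it satisfies (1) as soon as $c_1/\kappa\leqslant c$, which is true for small $\varepsilon$.

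{\em Step 3: invariance.} Apply Step 2 with a constant $c_1\in(\mu_M(P),c)$, and let the resulting function $\psi$ be of type $\mathfrak a^\gamma$. Let $U\subset G$ be a Euclidean neighborhood of the identity such that $\alpha\leqslant(c/c_1)\,g^*\alpha$ for $g\in U$. For each $g\in U$ write $g^*\beta=\beta+dd^ch_g$ with $h_g$ smooth. The function $h_g+g^*\psi$ satisfies (1) and is of type $(g^*\mathfrak a)^\gamma$.

The ideal $\mathfrak b=\sum_{g\in U}g^*\mathfrak a$ is the sum of finitely many of its terms. The set $\{g\in G\mid g^*\mathfrak a\subset\mathfrak b\}$ is Zariski closed and contains $U$, so it equals $G$. Thus $\mathfrak b$ is $G$-invariant. Remark \ref{rmk:Sum} produces a function of type $\mathfrak b^\gamma$ satisfying (1). It satisfies (2) because $\mathfrak b\supset\mathfrak a$.
\end{proof}

For a big divisor $L$ we denote by $v(\|L\|)$ the asymptotic order of vanishing of $L$ along $v$.

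\begin{cor}\label{cor:Siu} Let $X$ be a normal projective variety, let $M$ be an ample and $P$ a nef $\QQ$-divisor, and suppose that $\mu_M(P)<1$. Then for every divisorial valuation $v$ we have $$v(\|M-P\|)\leqslant\mu_M(P)\cdot S_M(v).$$
\end{cor}

\begin{proof} Fix a rational number $c\in(\mu_M(P),1)$. On a resolution of $X$ apply Theorem \ref{thm:Sub} to $M$ and $P+\varepsilon A$, where $A$ is ample and $\varepsilon$ is small. On a log resolution we get $M\equiv\{\theta\}+\gamma Z$ with $c\,\theta\geqslant\alpha$. Hence $c\{\theta\}-P$ is nef, and $M-P$ is the sum of $c\gamma Z$ and the big and nef class $(1-c)M+(c\{\theta\}-P)$. Thus $v(\|M-P\|)\leqslant c\,v(\psi)\leqslant c\,S_M(v)$.
\end{proof}

\section{The vanishing theorem}

\subsection{The main result} We use two forms of the $L^2$ existence theorem \cite[Chapter VIII, Theorems 4.5 and 6.1]{Dem}. Let $(U,\omega)$ be a K\"ahler manifold of dimension $n$, let $\mathcal L$ be a Hermitian line bundle with curvature $\Theta$, and let $j\geqslant1$. Then every $\bar\partial$-closed $L^2$ form of type $(n,j)$ with values in $\mathcal L$ is the $\bar\partial$ of an $L^2$ form, in each of the following cases:
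\begin{itemize}
\item[(a)] $\omega$ is complete, and every sum of $j$ eigenvalues of $\Theta$ with respect to $\omega$ is bounded below by a fixed positive constant;
\item[(b)] $U$ is Stein and $\Theta=\omega$.
\end{itemize}

\begin{thm}\label{thm:Main} Let $(X,\Delta)$ be a projective klt pair and let $G\subset\aut(X,\Delta)$ be a connected algebraic subgroup. Let $M$ be an ample and $P$ a nef $\QQ$-divisor, and let $D$ be a $\QQ$-Cartier Weil divisor. Suppose that $\delta_G(X,\Delta;M)\geqslant1$ and that $$B=D-(K_X+\Delta)-M+P$$ is nef. Then $H^j(X,\OO_X(D))=0$ for every $j>\mu_M(P)$.
\end{thm}

\begin{proof} Fix $j>\mu_M(P)$. We replace $M$, $P$ and $B$ by $(1-\varepsilon)M$, $P+\varepsilon M$ and $B+2\varepsilon M$ for a small rational $\varepsilon>0$. So we may assume that $P$ and $B$ are ample and that $\delta_G(X,\Delta;M)>1$. Choose $c$ with $\mu_M(P)<c<j$. Choose metrics $h_M$, $h_P$, $h_B$ whose curvatures $\beta$, $\alpha$, $\zeta$ are K\"ahler forms on $X$.

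{\em Step 1: an integrable weight.} Let $Y\to X$ be a $G$-equivariant resolution (see \cite[3.9.1]{Kol07}). We apply Theorem \ref{thm:Sub} on $Y$ to the pullback of $\beta$ and to the sum of the pullback of $\alpha$ and a small rational K\"ahler form. We obtain a function $\psi$ of type $\mathfrak b^\gamma$, with $\mathfrak b$ invariant, such that $\beta_\psi\in\CC(\alpha,c)$ on a Zariski open set.

Let $dV_\Delta$ be the measure on $X$ defined by a smooth metric on $K_X+\Delta$. Take a $G$-equivariant model on which $\mathfrak b$ is invertible and its zero divisor, the exceptional divisors and the strict transform of $\Delta$ together have simple normal crossings. Each of these prime divisors $E$ is $G$-invariant, because $G$ is connected. Hence $$\ord_E(\psi)\leqslant S_M(\ord_E)<A_{X,\Delta}(\ord_E).$$ It follows that \begin{equation}\label{eq:Int}\int_Xe^{-(1+\eta)\psi}\,dV_\Delta<\infty\qquad\mbox{for some }\eta>0.\end{equation}

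{\em Step 2: a complete metric.} Choose a section $s$ of an ample line bundle on $X$ such that the affine variety $U=\{s\neq0\}$ is smooth and disjoint from $\Delta$, and such that $\psi$ is smooth with $\beta_\psi\in\CC(\alpha,c)$ on $U$. Put $\sigma=\log|s|^2$, normalized so that $\sigma\leqslant-1$. On $U$ we have $$dd^c(-\log(-\sigma))\geqslant-C\zeta+\frac{i\partial\sigma\wedge\bar\partial\sigma}{2\pi\sigma^2}$$ for some $C>0$. Put $\psi_1=\psi-C^{-1}\log(-\sigma)$ and $$\omega=\beta+\zeta+dd^c\psi_1\geqslant\beta_\psi+\frac{i\partial\sigma\wedge\bar\partial\sigma}{2\pi C\sigma^2}.$$ Then $\omega\in\CC(\alpha,c)$. The metric $\omega$ is complete, since the exhaustion function $\log(-\sigma)$ has bounded gradient. The function $\psi_1$ is bounded above. All powers of $-\sigma$ are integrable with respect to $dV_\Delta$, so (\ref{eq:Int}) and H\"older's inequality give $\int_X e^{-\psi_1}dV_\Delta<\infty$.

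On $U$ we have $D-K_X=M+B-P$. We give the line bundle $\mathcal L=\OO_U(D-K_X)$ the metric $$h=h_M\,h_B\,h_P^{-1}\,e^{-\psi_1}.$$ Its curvature is $\omega-\alpha$. The eigenvalues of $\alpha$ with respect to $\omega$ are positive, with sum at most $c$. So every sum of $j$ eigenvalues of the curvature is at least $j-c>0$.

{\em Step 3: an $L^2$ resolution.} For an open set $V\subset X$ let $\mathcal F^k(V)$ be the space of $\mathcal L$-valued $(n,k)$-forms $u$ on $V\cap U$ such that $u$ and $\bar\partial u$ are $L^2$, with respect to $\omega$ and $h$, near every point of $V$. Since $\omega\geqslant\alpha/c$, smooth functions on $X$ have bounded gradient, so the sheaves $\mathcal F^k$ are fine. We claim that $(\mathcal F^\bullet,\bar\partial)$ is a resolution of $\OO_X(D)$.

A $\bar\partial$-closed element of $\mathcal F^0(V)$ is a holomorphic section $u$ of $\OO_X(D)$ on $V\cap U$. Up to a bounded factor its squared norm is $\int|u|^2e^{-\psi_1}dV_\Delta$, where $|u|$ is measured in a continuous metric on the $\QQ$-Cartier divisor $D$. If $u$ extends to $V$, then $|u|$ is locally bounded and the integral is locally finite. Conversely, suppose that the integral is locally finite. Since $\psi_1$ is bounded above and $\Delta\geqslant0$, the section $u$ is locally $L^2$ in the usual sense on the smooth locus of $V$. So it extends to the smooth locus, and then to $V$ because $\OO_X(D)$ is reflexive.

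Now let $V$ be a small Stein open set on which $\alpha=dd^c\rho$ with $\rho$ bounded. The manifold $V\cap U$ is Stein. The metric $he^{-\rho}$ is equivalent to $h$ and has curvature $\omega$. By (b), the complex $\mathcal F^\bullet$ is exact in positive degrees. This proves the claim.

Since $X$ is compact, $H^j(X,\OO_X(D))$ is therefore computed by the global $L^2$ forms on $U$. It vanishes by (a) and Step 2.
\end{proof}

\begin{rmk}\label{rmk:KV} Suppose that $N=D-(K_X+\Delta)$ is nef of numerical dimension $\nu$. Let $A$ be ample, and for $t,\varepsilon\in(0,1)$ put $M=t(N+\varepsilon A)$ and $P=t\varepsilon A$. Then $B=(1-t)N$ is nef. The number $S_M(v)$ is at most $t$ times the pseudoeffective threshold of $v$ with respect to $N+A$. Since the $\alpha$-invariant of $N+A$ is positive, we have $\delta(X,\Delta;M)\geqslant1$ for a small $t$ independent of $\varepsilon$. As $\varepsilon\to0$ the slope $\mu_M(P)$ tends to $n-\nu$. So Theorem \ref{thm:Main} contains Theorem \ref{thm:KV}.
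\end{rmk}

\begin{rmk} If $G$ acts transitively then $\delta_G=\infty$. So on a homogeneous variety there is no restriction on the size of $M$.
\end{rmk}

\subsection{Sharpness}

\begin{exa}\label{exa:Range} Let $X=\PP^k\times\PP^{n-k}$ and $M=-K_X$, so that $\delta(X;M)=1$. Let $P$ be the pullback of $-K_{\PP^k}$ and put $D=-P$. Then $B=0$ and $\mu_M(P)=k$, while $H^k(X,\OO_X(D))\neq0$.
\end{exa}

\begin{exa}\label{exa:Sharp} Let $X$ be the blow-up of the origin in $\PP^2=\mathbb{C}^2\cup H$, with exceptional curve $E$. It is spherical under $G=\mathrm{GL}_2(\mathbb{C})$, and up to scaling the only invariant divisorial valuations are $\ord_E$ and $\ord_H$. Put $D=2E$. Then $\chi(D)=0$ and $h^0(D)=1$, so $H^1(X,\OO_X(D))\neq0$. For $a>1$ and $0<\varepsilon<2$ take $$M=(a+1+\varepsilon)H-(a-1)E,\qquad P=a(H-E).$$ Then $B=(2-\varepsilon)H$ is nef and $\mu_M(P)=2a/(2a+\varepsilon)<1$. Let $\bar x$ be the barycenter of the interval $[a-1,a+1+\varepsilon]$ with respect to the measure $x\,dx$. We have $S_M(\ord_E)=\bar x-(a-1)$ and $S_M(\ord_H)=a+1+\varepsilon-\bar x$. Both numbers tend to $1+\varepsilon/2$ as $a\to\infty$. Thus $\delta_G(X;M)$ can be arbitrarily close to $1$, and the constant $1$ in Theorem \ref{thm:Main} cannot be lowered. Since $\ord_E(\|M-P\|)=1$, the constant in Corollary \ref{cor:Siu} is optimal as well.
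\end{exa}

\section{Fano varieties}

In this section $X$ is a klt $\QQ$-Fano variety and $G\subset\aut(X)$ is a connected algebraic subgroup. We write $\mu(P)=\mu_{-K_X}(P)$ and $\delta_G(X)=\delta_G(X;-K_X)$.

\begin{cor}\label{cor:Fano} Let $P$ be a nef $\QQ$-divisor, let $D$ be a $\QQ$-Cartier Weil divisor and let $0<\delta\leqslant\delta_G(X)$ be rational. If $D+P-(1-\delta)K_X$ is nef, then $$H^j(X,\OO_X(D))=0\qquad\mbox{for } j>\mu(P)/\delta.$$ In particular, if $X$ is $K$-semistable and $D+P$ is nef, then $H^j(X,\OO_X(D))=0$ for $j>\mu(P)$.
\end{cor}

\begin{proof} Apply Theorem \ref{thm:Main} with $M=-\delta K_X$. For the last statement use Theorem \ref{thm:Golota} with $G$ trivial.
\end{proof}

So a single nonzero cohomology group can prove $K$-instability.

\begin{exa} Let $X$ be the blow-up of a point in $\PP^3$ and let $P=3(H-E)$. Then $\mu(P)=27/14<2$, while $H^2(X,\OO_X(-P))\simeq H^2(\PP^2,\OO(-3))\neq0$. This recovers the well-known fact that $X$ is $K$-unstable.
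\end{exa}

By Siu's criterion, the class $-\mu(P)K_X-P$ is pseudoeffective for every nef $P$. The next proposition replaces pseudoeffectivity by nefness, at the cost of a factor which does not depend on the dimension.

\begin{prop}\label{prop:Nef} Suppose that $rK_X$ is Cartier. Then for every nef $\QQ$-divisor $P$ the class $$-\left(1+\frac{2r-1}{\delta_G(X)}\right)\mu(P)\,K_X-P$$ is nef.
\end{prop}

\begin{proof} Fix a rational number $0<\delta\leqslant\delta_G(X)$. By the cone theorem it suffices to consider a curve $C$ which spans an extremal ray and has $P\cdot C>0$. Let $\phi\colon X\to Z$ be the contraction of this ray. Let $\Gamma$ be an irreducible component of a fiber, of the maximal possible dimension $f\geqslant1$, and let $\tilde\Gamma\to\Gamma$ be a resolution.

By Theorem \ref{thm:KV}, the function $k\mapsto h^0(\tilde\Gamma,K_{\tilde\Gamma}-krK_X)$ agrees for $k\geqslant1$ with a polynomial of degree $f$. So it is nonzero for some $1\leqslant k\leqslant f+1$; put $t=kr$. The direct image of $\omega_{\tilde\Gamma}$ embeds into the dualizing sheaf of $\Gamma$, so $H^f(\Gamma,\OO_\Gamma(tK_X))\neq0$ by duality. Since $R^{f+1}\phi_*$ vanishes on coherent sheaves, we get $R^f\phi_*\OO_X(tK_X)\neq0$. Therefore $D=tK_X+\phi^*A$ satisfies $H^f(X,\OO_X(D))\neq0$ for every sufficiently ample divisor $A$ on $Z$.

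Let $s$ be a rational number with $s\,P\cdot C>(t-1+\delta)(-K_X\cdot C)$. Then $D+sP-(1-\delta)K_X$ is $\phi$-ample, and it is ample if $A$ is sufficiently ample. Corollary \ref{cor:Fano} gives $f\leqslant s\,\mu(P)/\delta$. Taking the infimum over $s$ we obtain $$\frac{P\cdot C}{-K_X\cdot C}\leqslant\frac{r(f+1)-1+\delta}{f\delta}\,\mu(P)\leqslant\left(1+\frac{2r-1}{\delta}\right)\mu(P).$$ It remains to let $\delta$ tend to $\delta_G(X)$.
\end{proof}

\section{Finite automorphism groups}

Let $G\subset\aut(X,\Delta)$ be a finite group preserving the numerical class of $M$. For a prime divisor $E$ on a smooth $G$-equivariant model of $X$, let $E_G$ be the sum of its distinct translates. Following \cite{Zhu21, LZ22} we put $$S^G_M(\ord_E)=\frac1{\Vol(M)}\int_0^\infty\Vol(M-tE_G)\,dt,\qquad\delta_G(X,\Delta;M)=\inf_E\frac{A_{X,\Delta}(\ord_E)}{S_M^G(\ord_E)}.$$ Note that the next statement concerns the whole cohomology group, and that $D$ does not have to be invariant.

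\begin{prop} Theorem \ref{thm:Main} holds for a finite group $G$ which preserves the numerical classes of $M$ and $P$.
\end{prop}

\begin{proof} We replace $M$ and $P$ by their averages over $G$. All the resolutions and forms in the proofs above, as well as the divisor $N$ and its metric in Step 2 of the proof of Theorem \ref{thm:Sub}, can then be chosen $G$-invariant.

In Step 1 of that proof we replace each function $\psi_j$, of type $\mathfrak a_j^{\gamma_j}$, by $\psi_j'=\gamma_j\log\sum_{g\in G}e^{g^*\psi_j/\gamma_j}$. By Remark \ref{rmk:Sum} the trace bound is preserved. For every translate $E'$ of $E$ we have $\ord_E(\psi_j')=\ord_{E'}(\psi_j')\leqslant\ord_{E'}(\psi_j)$. Hence $$\Vol(M-tE_G)\geqslant V(\psi_j)\qquad\mbox{for }0\leqslant t\leqslant\ord_E(\psi_j').$$ With this inequality in place of (\ref{eq:Vol}), Steps 1 and 2 give a function $\psi$ satisfying property (1) and the bound $v(\psi)\leqslant S_M^G(v)$ for all divisorial valuations $v$. If $\delta_G(X,\Delta;M)>1$, this implies (\ref{eq:Int}). The rest of the proof of Theorem \ref{thm:Main} does not use the group.
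\end{proof}

\begin{thebibliography}{DMS23}

\bibitem[BlJ20]{BlJ20} H. Blum, M. Jonsson, {\em Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020), 107062.

\bibitem[Che21]{Che21} G. Chen, {\em The J-equation and the supercritical deformed Hermitian--Yang--Mills equation}, Invent. Math. 225 (2021), 529--602.

\bibitem[Chi16]{Chi16} I. Chiose, {\em The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016), 603--615.

\bibitem[DMS23]{DMS23} V. Datar, R. Mete, J. Song, {\em Minimal slopes and bubbling for complex Hessian equations}, preprint, 2023.

\bibitem[Dem]{Dem} J.-P. Demailly, {\em Complex analytic and differential geometry}, online book.

\bibitem[Dem92]{Dem92} J.-P. Demailly, {\em Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992), 361--409.

\bibitem[Dem12]{Dem12} J.-P. Demailly, {\em Analytic methods in algebraic geometry}, International Press, 2012.

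\bibitem[FM26]{FM26} H. Fang, B. Ma, {\em The $J$-null locus and local regularity of weak solutions of the semistable $J$-equation}, arXiv:2609.26340.

\bibitem[Fu26]{Fu26} X. Fu, {\em On the Datar--Mete--Song minimal slope conjecture}, arXiv:2608.01198.

\bibitem[FO18]{FO18} K. Fujita, Y. Odaka, {\em On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018), 511--521.

\bibitem[Gol20]{Gol20} A. Golota, {\em Delta-invariants for Fano varieties with large automorphism groups}, Internat. J. Math. 31 (2020), 2050077.

\bibitem[Kaw82]{Kaw82} Y. Kawamata, {\em A generalization of Kodaira--Ramanujam's vanishing theorem}, Math. Ann. 261 (1982), 43--46.

\bibitem[Kol07]{Kol07} J. Koll\'ar, {\em Lectures on resolution of singularities}, Princeton University Press, 2007.

\bibitem[Lam99]{Lam99} A. Lamari, {\em Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier 49 (1999), 263--285.

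\bibitem[Liu26]{Liu26} J. Liu, {\em The J-equation at the birational minimal slope}, arXiv:2609.28411.

\bibitem[LZ22]{LZ22} Y. Liu, Z. Zhu, {\em Equivariant K-stability under finite group action}, Internat. J. Math. 33 (2022), 2250007.

\bibitem[Pop16]{Pop16} D. Popovici, {\em Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016), 649--655.

\bibitem[Vie82]{Vie82} E. Viehweg, {\em Vanishing theorems}, J. Reine Angew. Math. 335 (1982), 1--8.

\bibitem[Yau78]{Yau78} S.-T. Yau, {\em On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978), 339--411.

\bibitem[Zhu21]{Zhu21} Z. Zhu, {\em A note on equivariant K-stability}, Eur. J. Math. 7 (2021), 116--134.

\bibitem[Zh21]{Zh21} Z. Zhuang, {\em Equivariant K-stability and optimal destabilization}, Invent. Math. 226 (2021), 195--223.

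\end{thebibliography}

\end{document}
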